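\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Freiman's theorem with asymptotically optimal bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotically best bounds in Freiman's theorem. A finite set $A$ in a commutative group with $|A+A|\le K|A|$ is contained in a coset progression of rank at most $(2+o(1))K$ and size at most $2^{(2+o(1))K}|A|$. For sets of integers the progression can be taken proper, and the coefficient $2+o(1)$ becomes $1+o(1)$ when $|A|/K\to\infty$. These coefficients cannot be lowered. The results follow from a covering theorem for two different summands. As an application we confirm Freiman's conjecture on the volume of a set with given doubling up to a factor $2^{o(K)}$.
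\end{abstract}

\maketitle

\section{Introduction}

Freiman \cite{freiman} proved that a set of integers with a small sumset is a dense subset of a generalized arithmetic progression. Ruzsa \cite{r94} gave a new proof based on Pl\"unnecke's inequality, and Green and Ruzsa \cite{gr} extended the result to all commutative groups.

By a \emph{progression} of \emph{rank} $r$ we mean a set
\[ P=H+\{g_0+x_1g_1+\dots+x_rg_r:\ 0\le x_i<N_i\}, \]
where $H$ is a finite subgroup and the $N_i\ge2$ are integers. Its \emph{size} is $\|P\|=|H|N_1\cdots N_r$, and it is \emph{proper} if $|P|=\|P\|$. It is \emph{symmetric} if it is given with $g_0=0$ and ranges of the form $|x_i|\le M_i$. The theorem reads as follows.

\begin{Th}\label{fgr}
Let $A$ be a nonempty finite set in a commutative group, and let $|A+A|\le K|A|$. Then $A$ is contained in a progression of rank at most $d(K)$ and size at most $e^{h(K)}|A|$.
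\end{Th}

Sets without additive relations show that $d(K)$ and $h(K)$ grow at least linearly, and it has long been expected that this is their true order; see \cite{r09,schoen}. For integers, Chang \cite{chang} obtained the bound $O(K^2\log^3K)$ and Schoen \cite{schoen} obtained $K^{1+o(1)}$. Sanders \cite{sanders,sanders2} reached $K\log^{O(1)}K$ in every commutative group. A linear bound on the rank alone, at the price of a larger size, is also known \cite{bilu,chang,cs}.

The structure theorems behind these estimates have recently been improved \cite{fei,hkl,raghavan}. However, the passage to a progression containing the whole of $A$ is made by Chang's covering lemma, which loses a logarithm. By this route even the polynomial Freiman--Ruzsa conjecture would give only $K\log K$.

In groups of prime exponent the analogous problem was solved by compressions \cite{gt,ez,ezl}. A solution for every finite exponent has been announced by Fox and Pham \cite{fp}. We have not seen their argument, and we claim no priority for groups of finite exponent.

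Here we prove that the linear order is correct in general, and we find the coefficient. It costs little to allow two different summands. All implied constants in this paper are absolute.

\begin{Th}\label{main}
Let $A,B$ be nonempty finite sets in a commutative group, and assume that $|A+B|\le K\min(|A|,|B|)$. Then $A$ is contained in a progression of rank at most $2K+O(K^{14/15})$ and size at most
\[ 2^{2K+O(K^{14/15})}|A|. \]
\end{Th}

In a torsion-free group the answer also depends on the cardinality. For a set $A$ with $|A|=n$ and $|A+A|=Kn$ we define the real number $\kappa$ by
\begin{equation}\label{kappa}
\kappa n-\binom{\kappa}{2}=Kn,\qquad 1\le\kappa\le n .
\end{equation}
We have $K\le\kappa\le2K-1$ and $\kappa=K+O(K^2/n)$. Freiman's lemma \cite{freiman} states that if $A\subset\R^d$ does not lie in a hyperplane, then $|A+A|\ge(d+1)n-\binom{d+1}{2}$; in other words, $d\le\kappa-1$. The same quantity turns out to govern the size of the progression.

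\begin{Th}\label{proper}
Let $A$ be a nonempty finite set of integers, or of elements of any torsion-free commutative group, with $|A|=n$ and $|A+A|=Kn$. Then $A$ is contained in a proper progression of rank at most $\kappa+O(K/\log 2K)$ and size at most
\[ 2^{\kappa+O(K/\log 2K)}n. \]
\end{Th}

For all integers $n\ge\kappa\ge2$ there are sets that require rank at least $\kappa-1$ and size at least $2^{\kappa-2}n/\kappa$; see Section \ref{examples}. When $n=\kappa$ we have $\kappa=2K-1$. Thus both theorems are best possible apart from the error terms.

Freiman originally used the lattice points of a convex body in place of a progression. In this form we can keep the exact bound on the dimension. A map $\varphi$ is a \emph{Freiman isomorphism} on a set if, for elements of this set, $x_1+x_2=x_3+x_4$ is equivalent to $\varphi(x_1)+\varphi(x_2)=\varphi(x_3)+\varphi(x_4)$.

\begin{Th}\label{convex}
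Let $A,n,K$ be as in Theorem \ref{proper}, and let $G$ be the ambient group. There are an integer $d\le\kappa-1$, a set $A'\subset\Z^d$ not lying in a hyperplane, and an affine map $\varphi:\Z^d\to G$ with $\varphi(A')=A$, such that the following holds. The convex hull of $A'$ contains at most
\begin{equation}\label{volbound}
2^{\kappa-d+O(K^{14/15})}n
\end{equation}
lattice points, and $\varphi$ is a Freiman isomorphism on the set of these points.
\end{Th}

The \emph{Freiman dimension} of $A$ is the largest affine dimension of a Freiman isomorphic copy of $A$ in a lattice.

\begin{Cor}\label{volume}
Let $A\subset\Z^d$ have Freiman dimension $d$, and assume that $A-A$ generates $\Z^d$. Then the number of lattice points in the convex hull of $A$ is bounded by \eqref{volbound}. In particular, a set of integers of Freiman dimension $1$ lies in an arithmetic progression of length $2^{\kappa+O(K^{14/15})}n$.
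\end{Cor}

The number of these lattice points is called the volume of $A$. Freiman conjectured that, for given $n$ and $K$, it is largest for an interval followed by a geometric progression of ratio $2$; see \cite{fs}. The corollary confirms the conjectured value up to a factor $2^{o(K)}$. The exact conjecture remains open.

All these results come from the following covering theorem.

\begin{Th}\label{cover}
Let $A,B,K$ be as in Theorem \ref{main}, and let $0<\eps\le1/3$. There are an integer $m\le(2+6\eps)K$ and a symmetric progression $P$ of rank $O(\eps^{-2}\sqrt K\log^72K)$ and size
\[ \|P\|\le\exp\bigl(O(\eps^{-3}\sqrt K\log^{14}2K)\bigr)|A| \]
such that each of $A$ and $B$ is covered by $m$ translates of $P$.

If the group is torsion-free, $A=B$ and $|A|=n$, then we may also require that $m\le n$ and
\begin{equation}\label{robust}
mn-\binom m2\le(1+3\eps)Kn .
\end{equation}
\end{Th}

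The exponent $1/2$ of $K$ in the rank cannot be lowered, even if $3K$ translates are allowed. We have not tried to optimize the other exponents.

The proof starts from Sanders' covering by a quasi-polynomial number of translates. Pl\"unnecke's inequality for different summands allows us to absorb every popular difference into the progression. After that, as long as there are too many translates, about $\sqrt K$ random new generators merge a positive proportion of them.

\section{Popular differences}

We need Ruzsa's version of Pl\"unnecke's inequality for different summands \cite{r89}. It is the first case of the general inequality of Gyarmati, Matolcsi and Ruzsa \cite{gmr}.

\begin{Th}\label{plunn}
Let $A,B_1,\dots,B_k$ be nonempty finite sets in a commutative group, with $|A+B_i|\le\alpha_i|A|$. Some nonempty $X\subset A$ satisfies
\[ |X+B_1+\dots+B_k|\le\alpha_1\cdots\alpha_k|X| . \]
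In particular, $|B_1+\dots+B_k|\le\alpha_1\cdots\alpha_k|A|$.
\end{Th}

We also use two standard facts \cite{r09}. The first is the Pl\"unnecke--Ruzsa inequality: $|A+B|\le K|B|$ implies $|kA-lA|\le K^{k+l}|B|$. The second is Ruzsa's covering lemma: if $|C+M|\le\lambda|M|$, then $C\subset T+M-M$ for some $T\subset C$ with $|T|\le\lambda$. Our deepest tool is the following case of \cite[Theorem 1.1]{sanders}.

\begin{Th}\label{bog}
If $|A+A|\le K|A|$, then $2A-2A$ contains a proper progression of rank $O(\log^62K)$ with at least $\exp(-O(\log^72K))|A|$ elements.
\end{Th}

For a finite set $S$ let $\Span S$ be the set of all sums $\sum_{s\in S}c_ss$ with $c_s\in\{-1,0,1\}$. This is a symmetric progression of rank $|S|$ and size $3^{|S|}$.

The next lemma is a relative form of known bounds on the dimension of the set of popular differences; compare \cite{sanders3,sy}.

\begin{Lemma}\label{popular}
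Assume that $|A+M|\le e^L|M|$, and let $0<\eta\le1$. There is a set $\Lambda$ with $|\Lambda|\le2L/\eta$ such that every $d$ satisfying $|A\cap(A+d)|\ge\eta|A|$ belongs to $M-M+\Span\Lambda$.
\end{Lemma}

\begin{proof}
Consider sets $\Lambda=\{d_1,\dots,d_k\}$ of such differences for which
\[ Q=M+\{0,d_1\}+\dots+\{0,d_k\} \]
has exactly $2^k|M|$ elements. Since $|A+\{0,d_i\}|\le(2-\eta)|A|$, Theorem \ref{plunn} gives
\[ 2^k|M|\le(2-\eta)^k|A+M|\le2^ke^{L-\eta k/2}|M| . \]
Hence $k\le2L/\eta$. Take a maximal $\Lambda$. For any further difference $d$ of the given kind, $Q$ and $Q+d$ intersect. Thus $d\in Q-Q=M-M+\Span\Lambda$.
\end{proof}

We can now set up the initial covering.

\begin{Lemma}\label{start}
Let $A,B,K$ be as in Theorem \ref{main}, and put $C=A\cup B$. There are a number $L=O(\log^72K)$, a set $T\subset C$ with $|T|\le e^L$, and a symmetric progression $Y$ of rank $r_0=O(L\sqrt K)$ and size at most $3^{r_0}K^5|A|$, with the following properties. We have $C\subset T+Y$, and $Y$ contains every $d$ for which
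\[ |A\cap(A+d)|\ge|A|/\sqrt K\quad\text{or}\quad|B\cap(B+d)|\ge|B|/\sqrt K . \]
\end{Lemma}

\begin{proof}
As $|B|\le K|A|$, we have $|kA-lA|\le K^{k+l+1}|A|$. In particular $|A+A|\le K^3|A|$. Let $M\subset2A-2A$ be the progression given by Theorem \ref{bog}; then $\|M\|=|M|\le K^5|A|$.

By the covering lemma, $B$ lies in at most $K$ translates of $A-A$. Consequently
\[ |C+M|\le|3A-2A|+K|3A-3A|\le2K^8|A|\le e^L|M| \]
for a suitable $L=O(\log^72K)$, which we take to be at least the rank of $M$. A second application of the covering lemma yields $T$ with $C\subset T+M-M$.

Finally, apply Lemma \ref{popular} to $A$ and to $B$ with $\eta=K^{-1/2}$, obtaining sets $\Lambda_1,\Lambda_2$, and put $Y=M-M+\Span\Lambda_1+\Span\Lambda_2$.
\end{proof}

\section{Reducing the number of translates}

In this section $A,B,K,\eps$ are as in Theorem \ref{cover}, $C=A\cup B$ and $n=|A|$. We speak of the \emph{ordered case} if the group is torsion-free and $A=B$. Put
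\[ F(x)=\begin{cases} xn-\binom x2&\text{in the ordered case},\\ xn/2&\text{otherwise}.\end{cases} \]

The following lemma is the main step of the paper. The use of smallest and largest elements in its proof is borrowed from the superadditivity theorem of \cite{gmr2}. The sampling is similar in spirit to the argument of Katz and Trevisan \cite{kt} for locally decodable codes.

\begin{Lemma}\label{shrink}
Let $Y=-Y$ be a set containing every $d$ with $|A\cap(A+d)|\ge n/\sqrt K$. Suppose that $C$ is partitioned into classes $C_t$, $t\in T$, where $t\in C_t\subset t+Y$. Let $m$ be the number of classes that meet $B$. If
\begin{equation}\label{many}
F(m)>(1+3\eps)Kn,
\end{equation}
then there are sets $S\subset C$ and $T'\subset T$ such that $|S|=O(\sqrt K/\eps)$, $|T'|\le|T|-\eps m/64$ and
\[ C\subset T'+5Y+\Span S . \]
\end{Lemma}

\begin{proof}
Given $S$, call two different elements $t,u\in T$ \emph{neighbours} if $t-u\in4Y+\Span S$. It is enough to find an $S$ of the required cardinality for which at least $\eps m/32$ elements have a neighbour. Indeed, take a spanning forest of the resulting graph and colour it properly with two colours. From each tree with more than one vertex delete the larger colour class. Every deleted element has a neighbour that is kept, so the remaining set $T'$ has the required properties.

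Call $t\in T$ \emph{isolated} if $t-u\notin4Y$ for all $u\in T\setminus\{t\}$. Observe that
\begin{equation}\label{iso}
C\cap(t+3Y)=C_t\qquad\text{if $t$ is isolated.}
\end{equation}
Let $I$ be the set of isolated elements whose class meets $B$, and put $k=|I|$. If $k<(1-\eps)m$, we can take $S=\emptyset$. So assume that $k\ge(1-\eps)m$. Since $F(x)/x$ is nonincreasing, \eqref{many} implies
\begin{equation}\label{many2}
F(k)\ge(1-\eps)F(m)>(1+\eps)Kn .
\end{equation}

\smallskip
\emph{Step 1: a family of sums.}
To each pair $(a,t)\in A\times I$ we assign an element $b(a,t)\in B\cap C_t$. Outside the ordered case we fix one element of $B\cap C_t$, denote it by both $t^-$ and $t^+$, and let $b(a,t)$ be this element. In the ordered case we fix a translation-invariant linear order on the group generated by $A$. We put $t^-=\min C_t$, $t^+=\max C_t$, and
\[ b(a,t)=\begin{cases} t^+&\text{if $a\in C_u$ with $u\in I$ and $u>t$},\\ t^-&\text{otherwise}.\end{cases} \]
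The \emph{sum} of the pair $(a,t)$ is $a+b(a,t)\in A+B$.

For a fixed $t$, different elements $a$ give different sums. This needs proof only in the ordered case. Suppose that $a+t^+=a'+t^-$, where $a\in C_u$, $u\in I$ and $u>t$. Then $a'\in u+3Y$, so $a'\in C_u$ by \eqref{iso}, and $b(a',t)=t^+$ as well. Thus two pairs with the same $t$ and the same sum use the same element $b$, and they coincide.

A \emph{collision} consists of two different pairs $(a,t)$ and $(a',t')$ with the same sum. With $b=b(a,t)$ and $b'=b(a',t')$ we then have
\begin{equation}\label{coll}
a+b=a'+b',\qquad t\ne t' .
\end{equation}
We call the collision \emph{trivial} if $a'\in C_t$. In this case $a=b'+(a'-b)\in t'+3Y$, and so $a\in C_{t'}$. Hence the definition is symmetric. Moreover, a pair $(a,t)$ belongs to at most one trivial collision, because $a$ determines $t'$, and then the sum determines $a'$. So there are at most $kn/2$ trivial collisions.

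In the ordered case we can say more. If a collision is trivial and $t<t'$, then \eqref{coll} reads $a+t^+=a'+(t')^-$. Here $a\ge(t')^-$ and $t^+\ge a'$, so both inequalities must be equalities. Thus there are at most $\binom k2$ trivial collisions.

Delete one pair from each trivial collision. Let $\Omega$ be the set of remaining pairs, and put $N=|\Omega|$. No collision within $\Omega$ is trivial. We have $N\ge F(k)$, so by \eqref{many2}
\[ N>(1+\eps)Kn,\qquad N\ge kn/2 . \]

\smallskip
\emph{Step 2: many collisions.}
Put $q=\max\bigl(2,\lceil N/(2Kn)\rceil\bigr)$. Then
\begin{equation}\label{qlow}
q-1\ge\frac q2\ge\frac{k}{8K}.
\end{equation}
From $\Omega$ form as many disjoint \emph{blocks} as possible, each consisting of $q$ pairs with a common sum. There are at most $Kn$ sums, so at most $(q-1)Kn$ pairs are left over. This number is less than $N/(1+\eps)$ if $q=2$, and less than $N/2$ if $q>2$. In either case the blocks contain at least $\eps N/2\ge\eps kn/4$ pairs.

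Call $t\in I$ \emph{rich} if at least $\eps n/8$ pairs of the form $(a,t)$ lie in blocks. There are at least $\eps k/8$ rich elements.

For a rich $t$ we define a bipartite graph $\Gamma_t$ with parts $A$ and $I$. We join $a$ to $t'\ne t$ if $(a,t)$ lies in a block that also contains a pair of the form $(a',t')$. The pairs of a block have different second coordinates, so each $a$ has degree $q-1$ or $0$. By \eqref{qlow}, the density $\theta$ of $\Gamma_t$ (the number of its edges divided by $nk$) satisfies
\begin{equation}\label{dens}
\theta\ge\frac{\eps(q-1)}{8k}\ge\frac{\eps}{64K}.
\end{equation}

If $a$ is joined to $t'$, then $a+b-b'\in A$ for some $b\in\{t^-,t^+\}$ and $b'\in\{(t')^-,(t')^+\}$. None of these at most four differences $b-b'$ lies in $Y$, since $t-t'\notin3Y$. By the assumption on $Y$, the degree of each $t'$ is therefore at most $4n/\sqrt K$.

\smallskip
\emph{Step 3: sampling.}
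Let $s=\lceil1000\sqrt K/\eps\rceil$. Choose $a_1,\dots,a_s\in A$ and $t_1,\dots,t_s\in I$ uniformly and independently, and put
\[ S=\{a_i,\ t_i^-,\ t_i^+:\ 1\le i\le s\}. \]
For a rich $t$, let $\xi$ be the number of pairs $(i,j)$ such that $a_i$ is joined to $t_j$ in $\Gamma_t$. Its expectation is $s^2\theta$. Two such events are independent unless they share an index, so the degree bounds give
\[ \operatorname{Var}\xi\le s^2\theta+s^3\theta\,\frac{q-1}{k}+s^3\theta\,\frac4{\sqrt K}. \]
By Chebyshev's inequality and the two estimates in \eqref{dens},
\[ \Pr(\xi=0)\le\frac{64K}{\eps s^2}+\frac{8}{\eps s}+\frac{256\sqrt K}{\eps s}<\frac12 . \]
Hence we can fix the sample so that $\xi>0$ for at least $\eps k/16\ge\eps m/32$ rich elements $t$.

For each such $t$ there is a collision \eqref{coll} with $a,b'\in S$ and $b\in C_t$. It is not trivial, so $a'\in C_u$ for some $u\ne t$. Then
\[ t-u=(t-b)+(b'-a)+(a'-u)\in2Y+\Span S , \]
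and $t$ has a neighbour, as required.
\end{proof}

\section{The covering theorem}

\begin{proof}[Proof of Theorem \ref{cover}]
Start with the sets $T$ and $Y$ of Lemma \ref{start}, and repeat the following step.

Partition $C$ into classes with $t\in C_t\subset t+Y$. By interchanging $A$ and $B$ if necessary, assume that at least as many classes meet $B$ as meet $A$. Their number $m$ then satisfies $m\ge|T|/2$. If \eqref{many} fails, we stop. Otherwise we apply Lemma \ref{shrink}, and replace $T$ by $T'$ and $Y$ by $5Y+\Span S$. The new $Y$ is again a symmetric progression, and it contains the old one.

Each step multiplies $|T|$ by at most $1-\eps/128$, so the process stops after $J\le128L/\eps$ steps. Let $P$ be the final progression $Y$. Its rank is
\[ r=O\bigl(L\sqrt K+J\sqrt K/\eps\bigr)=O(\eps^{-2}L\sqrt K). \]
Each step multiplies the size by at most $5^r$, whence
\[ \|P\|\le5^{r(J+1)}K^5|A|\le\exp\bigl(O(\eps^{-3}L^2\sqrt K)\bigr)|A| . \]

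Both $A$ and $B$ are covered by $m$ translates of $P$, and $F(m)\le(1+3\eps)Kn$. In the ordered case $m\le n$, and this inequality is \eqref{robust}. In both cases $F(m)\ge mn/2$, so $m\le(2+6\eps)K$.
\end{proof}

From now on we use Theorem \ref{cover} with $\eps=K^{-1/7}/3$. It gives $A\subset T+P$ with $|T|=m\le2K+O(K^{6/7})$, where the rank $r$ and the size of $P$ satisfy
\begin{equation}\label{core}
r=O(K^{11/14}\log^72K),\qquad\|P\|\le\exp\bigl(O(K^{14/15})\bigr)|A| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Write $T=\{t_0,\dots,t_{m-1}\}$. Then $A$ is contained in
\[ t_0+\{0,t_1-t_0\}+\dots+\{0,t_{m-1}-t_0\}+P , \]
a progression of rank $m-1+r$ and size $2^{m-1}\|P\|$.
\end{proof}

In the situation of Theorems \ref{proper} and \ref{convex} we have the better estimate
\begin{equation}\label{mk}
m\le\kappa+O(K^{13/14}).
\end{equation}
Indeed, if $m>\kappa$, then \eqref{kappa}, \eqref{robust} and $m\le n$ give
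\[ 3\eps Kn\ge(m-\kappa)\Bigl(n-\frac{m+\kappa-1}2\Bigr)\ge\frac{n(m-\kappa)^2}{2m}. \]
Thus $(m-\kappa)^2\le6\eps Km\le24\eps K^2$.

\section{An application to volumes}

For a $d$-dimensional lattice polytope $\Pi\subset\R^d$ we write $V(\Pi)=d!\vol\Pi$, with $V(\Pi)=1$ if $d=0$. This is a positive integer, and Blichfeldt's inequality \cite{blichfeldt} states that
\begin{equation}\label{blich}
|\Pi\cap\Z^d|\le V(\Pi)+d .
\end{equation}

We remove unwanted relations by projecting along them, as in \cite{freiman,bilu}. The point of the next lemma is that, in terms of $V$, the cost of a projection does not depend on the dimension. The estimate used is a special case of an inequality of Rogers and Shephard \cite{rs}.

\begin{Lemma}\label{project}
Let $\Pi\subset\R^h$ be an $h$-dimensional lattice polytope, $\varphi$ an affine map from $\Z^h$ to a torsion-free commutative group, and $\sigma\ge1$. Then $\varphi=\psi\circ\pi$, where $\pi:\Z^h\to\Z^d$ is a surjective homomorphism and $\psi$ is affine, such that the polytope $\Pi'=\pi(\Pi)$ satisfies
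\[ V(\Pi')\le\sigma^{h-d}V(\Pi), \]
and the linear part of $\psi$ vanishes at no nonzero lattice point of $\sigma(\Pi'-\Pi')$.
\end{Lemma}

\begin{proof}
If the linear part of $\varphi$ vanishes at no nonzero lattice point of $\sigma(\Pi-\Pi)$, let $\pi$ be the identity. Otherwise let $w$ be such a point. After a unimodular change of coordinates, $w$ is a positive integer multiple of the last basis vector. Since the group is torsion-free, $\varphi$ factors through the projection $\pi_1$ that deletes the last coordinate.

The length of the chord of $\Pi$ above a point of $\pi_1(\Pi)$ is a nonnegative concave function, and its maximum is at least $1/\sigma$. The region under its graph contains a cone of height $1/\sigma$ over $\pi_1(\Pi)$. Hence
\[ \vol\Pi\ge\frac{\vol\pi_1(\Pi)}{\sigma h}, \]
that is, $V(\pi_1(\Pi))\le\sigma V(\Pi)$. The lemma follows by induction on $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
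We have $A\subset T+P$, where $T=\{t_0,\dots,t_{m-1}\}$ and $P=\{\sum y_ig_i:|y_i|\le M_i\}$ satisfy \eqref{core} and \eqref{mk}. Put $h=m-1+r$; then $h=O(K)$. Let $\Pi\subset\R^h$ be the product of the standard simplex in $\R^{m-1}$ and the box $\prod[-M_i,M_i]$. The affine map
\[ (x,y)\mapsto t_0+\sum x_i(t_i-t_0)+\sum y_ig_i \]
takes the lattice points of $\Pi$ onto $T+P$, and
\[ V(\Pi)=\frac{h!}{(m-1)!}\prod2M_i\le h^r\|P\| . \]

Apply Lemma \ref{project} with $\sigma=2$. We get a polytope $\Pi'\subset\R^{d'}$ and an affine map $\psi$ that is a Freiman isomorphism on $\Pi'\cap\Z^{d'}$. The image of this set contains $A$. By \eqref{blich}, \eqref{core} and \eqref{mk},
\[ |\Pi'\cap\Z^{d'}|\le(h+1)2^{h-d'}h^r\|P\|\le2^{\kappa-d'+O(K^{14/15})}n . \]

Let $A'$ be the preimage of $A$ in $\Pi'\cap\Z^{d'}$, and let $d\le d'$ be its affine dimension. Identify the lattice points of its affine hull with $\Z^d$, and let $\varphi$ be the restriction of $\psi$. The convex hull of $A'$ lies in $\Pi'$, which gives \eqref{volbound}. Since $|A'+A'|=Kn$, Freiman's lemma gives $d\le\kappa-1$.
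\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
Theorem \ref{convex} gives a copy $A'\subset\Z^{d_1}$ and an affine map $\varphi:\Z^{d_1}\to\Z^d$. This map is surjective, because $A-A$ generates $\Z^d$, and so $d_1\ge d$. By the definition of the Freiman dimension, $d_1\le d$. Hence $\varphi$ is an affine automorphism of $\Z^d$, and the convex hulls of $A'$ and $A$ contain the same number of lattice points.
\end{proof}

\section{Finding a proper progression}

In this section we prove Theorem \ref{proper}. First we make the translates proper and disjoint, and then we join them into one progression.

We use the following form of the discrete John theorem, which is due to Berg and Henk \cite{bh}. There is a $\gamma\le\exp(O(\log^22d))$ such that, for every symmetric convex body $\Pi\subset\R^d$, the lattice $\Z^d$ has a basis $b_1,\dots,b_d$ with
\begin{equation}\label{john}
\Pi\subset\Bigl\{\sum x_ib_i:\ |x_i|\le M_i\Bigr\}\subset\gamma\Pi .
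\end{equation}
Here the $x_i$ are real, and $M_i$ is the maximum of the $i$th coordinate on $\Pi$. To see this, choose by John's theorem a Euclidean norm whose unit ball $E$ satisfies $E\subset\Pi\subset\sqrt d\,E$. By Seysen's theorem \cite{seysen} there is a basis whose dual basis $b_i^*$ satisfies $\sum\|b_i\|\,\|b_i^*\|\le\exp(O(\log^22d))$. As $M_i\le\sqrt d\,\|b_i^*\|$, we get \eqref{john}.

\begin{Lemma}\label{disjoint}
Let $P$ be a symmetric progression of rank $r\ge1$ in a torsion-free commutative group, and let $|T|=m$. Then $T+P$ is covered by at most $m$ pairwise disjoint translates of a proper progression $Q$ of rank at most $r$, with
\[ |Q|\le\exp\bigl(O(r\log^2(2rm))\bigr)\|P\| . \]
\end{Lemma}

\begin{proof}
Let $\gamma\le\exp(O(\log^22r))$ be admissible in \eqref{john} for all $d\le r$. Put $R=2m+1$ and $\sigma=2Rm\gamma$. Apply Lemma \ref{project} to the box that defines $P$. We get a symmetric lattice polytope $\Pi\subset\R^d$ with $d\le r$ and $V(\Pi)\le\sigma^rr!\,\|P\|$. We also get a homomorphism $\psi$ that is injective on $\sigma\Pi\cap\Z^d$ and satisfies $P\subset\psi(\Pi\cap\Z^d)$.

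Use the basis in \eqref{john} for coordinates. The $M_i$ are positive integers. Let $D_j$ denote the set of lattice points with $|x_i|\le jM_i$ for all $i$. Then $P\subset\psi(D_1)$, the map $\psi$ is injective on $D_{2Rm}$, and $\prod M_i\le\gamma^rV(\Pi)$. We define
\[ Q=\psi\bigl(\{x\in\Z^d:\ 0\le x_i<RM_i\}\bigr). \]
This progression is proper and has the required size.

Join two elements of $T$ if their difference lies in $\psi(D_{2R})$. Consider a component of this graph, and fix an element $t_0$ in it. Every element of the component can be written as $t=t_0+\psi(x_t)$ with $x_t\in D_{2R(m-1)}$.

Cut $\Z^d$ by a grid into cells with sides $RM_1,\dots,RM_d$. In the $i$th direction the grid has $RM_i>2mM_i$ possible positions, and each box $x_t+D_1$ is cut in only $2M_i$ of them. So we can place the grid so that each of these boxes lies in a single cell. The cell containing $x_t+D_1$ lies in $x_t+D_R\subset D_{2Rm}$. Under $t_0+\psi$ these cells therefore go to disjoint translates of $Q$, which cover the sets $t+P$ of the component.

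The translate used for $t$ lies in $t+\psi(D_R)$. Hence translates belonging to different components are disjoint too.
\end{proof}

The next step uses the coin-weighing argument of Erd\H os and R\'enyi \cite{er}.

\begin{Lemma}\label{join}
In a torsion-free commutative group, the union of $m$ pairwise disjoint translates of a proper progression $Q$ of rank $d$ is contained in a proper progression of rank $d+m-1+j$ and size $2^{m-1+j}|Q|$, where $j=O(m/\log2m)$.
\end{Lemma}

\begin{proof}
We may assume that $m\ge2$, and that the translates are $u_i+Q$ for $0\le i<m$, with $u_0=0$.

Call $c\in\{-1,0,1\}^{m-1}$ \emph{bad} if two of its nonzero entries are equal. We claim that there is a $j\times(m-1)$ matrix $W$ of zeros and ones, with $j=O(m/\log2m)$, such that $Wc\notin\{-1,0,1\}^j$ for every bad $c$.

Choose the entries at random. If a bad $c$ has $w$ nonzero entries, then its scalar product with a given row lies in $\{-1,0,1\}$ with probability at most $\min(1-2^{-w},3/\sqrt w)$. This is at most $w^{-\delta}$ for an absolute $\delta>0$. Treating $w\le\sqrt m$ and $w>\sqrt m$ separately, we see that the probability of failure is at most
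\[ \sqrt m\,(2m)^{\sqrt m}\,2^{-\delta j}+3^mm^{-\delta j/2}. \]
This is less than $1$ if $j$ is a sufficiently large multiple of $m/\log2m$, which proves the claim.

Take a nonzero group element $z$ and a large integer $N$. Put $z_l=N^lz$ for $1\le l\le j$, and $v_i=u_i-\sum_lW_{li}z_l$ for $1\le i<m$. The progression
\[ Q+\sum_{i=1}^{m-1}\{0,v_i\}+\sum_{l=1}^j\{0,z_l\} \]
contains every $u_i+Q$. We show that it is proper.

Two representations of the same element give an equation
\[ (q-q')+\sum_ic_iu_i+\sum_l\bigl(c'_l-(Wc)_l\bigr)z_l=0, \]
where $q,q'\in Q$ and all $c_i,c'_l\in\{-1,0,1\}$. The sum of the first two terms ranges over a finite set that does not depend on $N$. For large $N$ we must therefore have
\[ c'=Wc,\qquad q-q'+\sum c_iu_i=0 . \]
By the first equation, $c$ is not bad. If $c\ne0$, then $\sum c_iu_i$ is the difference of two distinct elements among $u_0,\dots,u_{m-1}$, and the second equation contradicts disjointness. Hence $c=0$, $c'=0$ and $q=q'$. Since $Q$ is proper, the two representations coincide.
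\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
Apply Lemma \ref{disjoint} to the covering $A\subset T+P$, and then apply Lemma \ref{join}. (If $r=0$, the first step is not needed.) By \eqref{core} we have $r\log^2(2rm)=O(K^{14/15})$, and $j=O(K/\log2K)$. The stated bounds now follow from \eqref{core} and \eqref{mk}.
\end{proof}

\section{Examples}\label{examples}

We first look at Freiman's examples. Let $e_1,\dots,e_d$ be the standard basis of $\Z^d$. For $\ell\ge1$ and $j\ge0$ put
\[ A=\{0,e_1,2e_1,\dots,\ell e_1\}\cup\{2^i\ell e_1:1\le i\le j\}\cup\{e_2,\dots,e_d\}, \]
so that $n=\ell+j+d$. The first part is an arithmetic progression, and each further point increases the sumset by at most the new cardinality of the set. By induction, $\kappa\le j+d+1$.

A Freiman isomorphic copy of $A$ is determined by the images of $0,e_1,\dots,e_d$, so the Freiman dimension is $d$. The volume exceeds
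\[ 2^j\ell\ge\frac{2^jn}{j+d+1}\ge\frac{2^{\kappa-d-1}n}{\kappa}. \]
Thus Corollary \ref{volume} is sharp up to its error term in every dimension.

Now take $j=0$. By Freiman's lemma, $\kappa=d+1$. Let $P\subset\Q^d$ be a progression containing $A$. Its rank is at least $d=\kappa-1$, and $d-1$ of its generators are linearly independent modulo $\Q e_1$. Once the coefficients of the other generators are fixed, at most one choice of these $d-1$ coefficients gives a point on the first axis. Hence
\[ \|P\|\ge2^{d-1}(\ell+1)\ge2^{\kappa-2}n/\kappa . \]
This is the lower bound stated after Theorem \ref{proper}. The case $\ell=1$ has $\kappa=2K-1$, and it shows that Theorem \ref{main} is asymptotically sharp.

The same bounds hold for sets of integers. Map $A$ to $\Z$ by $x\mapsto\sum x_iN^i$, and suppose that the image lies in a progression of size at most a given number $U$. The affine relations among the coefficient vectors of its elements are spanned by integer relations whose coefficients are bounded in terms of $U$ and $n$. For large $N$ these relations hold in $A$ itself. Thus $A$ lies in a progression in $\Q^d$ of the same rank and size, and the estimates above apply.

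Finally, we show that the rank in Theorem \ref{cover} cannot be much smaller. Let
\[ A=\{e_i+e_{k+j}:\ 1\le i,j\le k\}\subset\Z^{2k}. \]
Here $|A|=k^2$ and $|A+A|=\binom{k+1}2^2$, so $K=(k+1)^2/4$. A progression of rank $r\le k/10$ lies in a translate of a subspace of dimension at most $r$. Modulo this subspace, some $2k-r$ of the basis vectors remain independent, so $A$ meets at least $(k-r)^2$ of its translates. For large $k$ this number exceeds $3K$. Therefore a covering of $A$ by $3K$ translates of a progression requires rank greater than $\sqrt K/10$.

\end{document}
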